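# Bisector estimates for Kleinian groups beyond the Lax–Phillips exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sharpen and extend Vinogradov's effective bisector estimate for a discrete group $\Gamma<\mathrm{PSL}(2,\mathbb C)$ of infinite covolume and critical exponent $\delta$. For geometrically finite groups with $\delta>1$ we lower the error exponent from $\frac{10\delta+1}{11}$ to $\delta-1+\frac1\delta$, which improves on Lax and Phillips even for balls. For convex cocompact groups we remove the condition $\delta>1$ and obtain a finite expansion with error exponent $\max\{\frac{\delta(\delta+1)}{\delta+2},\delta_\circ\}$. Here $\delta_\circ\le1$ measures the intersections of the limit set with circles.

## 1. Introduction

**1.1. Lattice point counting problem.** Let $|g|$ be the operator norm of $g\in\mathrm{PSL}(2,\mathbb C)$, so that $|g|^2=e^{d(o,go)}$ for a base point $o\in\mathbb H^3$. We say that an asymptotic formula for a sum over $|\gamma|<T$ has *exponent* $\theta$ if its error is $O(T^{2\theta+\varepsilon})$.

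For geometrically finite $\Gamma$ with $\delta>1$, Lax and Phillips [LP] counted the elements of a ball with exponent $\frac{\delta+1}2$. This is still the benchmark. For the related problem of circle packings it was reached only recently, by Edwards [E], improving on [KL]. Jakobson and Naud [JN] predict for convex cocompact surfaces that the true exponent is $\delta/2$, once finitely many resonances are included in the main term.

**1.2. Sector and bisector count.** To count in more general regions one weights $\gamma=k_1ak_2$ by harmonics in $k_1$ and $k_2$. Bourgain, Kontorovich and Sarnak [BKS] did this effectively in $\mathrm{SL}(2,\mathbb R)$, and Oh and Shah [OS] found the main term in every dimension. Vinogradov [V] proved an effective estimate in $\mathrm{PSL}(2,\mathbb C)$ for $\delta>1$, with exponent $\frac{10\delta+1}{11}$. Mohammadi and Oh [MO] obtained power savings in higher dimensions; see also [EO]. When $\delta\le1$, power savings come from exponential mixing (see [SW]), whose rate is not explicit.

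**1.3. Methods.** At frequency $t$, only directions within $1/t$ of the limit set affect the count. This principle is familiar from the work of Dyatlov and Zahl [DZ]. Together with a differential equation for matrix coefficients in the style of Ratner [Ra], it gives our first theorem.

The second theorem needs a fractal uncertainty principle with an explicit exponent. Such principles originate in [DZ]; see [BD] and [Co] for general ones, and [CD] for an explicit exponent on surfaces. Our proof first treats typical dilations of the limit set, and then shows that an extremal example cannot avoid them. This scheme is inspired by the proofs of Furstenberg's slicing conjecture by Wu [Wu] and Austin [Au]. We also use the butterfly factorization from numerical analysis [CDY] and Shmerkin's inverse theorem [Sh].

## 2. Statement of results

**2.1. Bisector count.** Throughout, $\Gamma$ is non-elementary, geometrically finite and of infinite covolume, with limit set $\Lambda$. Thus $0<\delta<2$.

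As in [V], let $Y_{a'a;b'bc}(K(g))$ be a generalized spherical harmonic. It is a product of $L^2$-normalized matrix coefficients of $k_1(g)$ and $k_2(g)$, in the representations of dimensions $2a'+1$ and $2a+1$. The integer $c$ labels their common character of the diagonal subgroup of $\mathrm{PSU}(2)$. Put
$$N(T)=\sum_{\gamma\in\Gamma,\ |\gamma|<T}Y_{a'a;b'bc}(K(\gamma)),\qquad L=(a+1)(a'+1).$$

**Theorem 2.1.** *Let $\delta>1$, and let $s_n(2-s_n)$, with $\delta=s_0>s_1>\dots>s_d>1$, be the distinct eigenvalues below $1$ of the Laplacian on $\Gamma\backslash\mathbb H^3$. There are constants $c_n$, depending on the harmonic, such that*
$$N(T)=\mathbf 1_{\{c=0\}}\sum_{n=0}^dc_nT^{2s_n}+O_{\Gamma,\varepsilon}\big(L^4\,T^{2(\delta-1+1/\delta)+\varepsilon}\big).$$

The coefficient $c_0$ is necessarily the one computed in [V]. We have $\delta-1+\frac1\delta<\frac{\delta+1}2$ for all $1<\delta<2$. For the Apollonian group, the exponents of [V], of [LP] and of Theorem 2.1 are about $1.278$, $1.153$ and $1.072$.

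The factor $L^4$ replaces $L^{15/11}$ in [V]. This costs nothing: the error term of [V] beats the trivial bound only when $L\ll T^{4(\delta-1)/19}$, and in that range ours is smaller.

**2.2. Groups without cusps.** Let $\delta_\circ$ be the infimum of all $k$ with the following property. Uniformly in the circle $C$ and in $0<r<1$, the points of $\Lambda$ within distance $r$ of $C$ can be covered by $O(r^{-k})$ discs of radius $r$. Clearly $\delta_\circ\le\min(1,\delta)$. Put
$$\kappa=\max\Big\{\frac\delta2,\ \delta_\circ\Big\},\qquad \theta=\max\Big\{\frac{\delta(\delta+1)}{\delta+2},\ \delta_\circ\Big\}.$$

**Theorem 2.2.** *Let $\Gamma$ be convex cocompact, with any value of $\delta$, and let $\varepsilon>0$. There is a finite set $\mathcal R\subset\{\kappa<\Re s\le\delta\}$, independent of the harmonic, and there are polynomials $p_\rho$, such that*
$$E(T):=N(T)-\sum_{\rho\in\mathcal R}p_\rho(\log T)\,T^{2\rho}\ \ll_{\Gamma,\varepsilon}\ L^4\,T^{2\theta+\varepsilon}.$$
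*Moreover, for each fixed harmonic,*
$$\Big(\frac1T\int_T^{2T}|E(u)|^2\,du\Big)^{1/2}\ll T^{2\max\{\kappa,\ \delta-1/2\}+\varepsilon}.$$

For algebraic groups, $\delta_\circ$ may be replaced by a group-theoretic quantity.

**Proposition 2.3.** *Let $\Gamma$ be convex cocompact with algebraic matrix entries. Let $\delta_F$ be the supremum of the critical exponents of the stabilizers of circles in $\Gamma$. Then $\kappa=\max\{\delta/2,\delta_F\}$, and hence $\theta=\max\{\frac{\delta(\delta+1)}{\delta+2},\delta_F\}$.*

**Remark 2.4.** The exponent $\frac{\delta(\delta+1)}{\delta+2}$ equals Selberg's $\frac23$ at $\delta=1$ and the Lax–Phillips $\frac32$ at $\delta=2$. It is asymptotic to the conjectural $\delta/2$ as $\delta\to0$. Theorem 2.2 gives this exponent for every convex cocompact group with $\delta\ge\sqrt2$, and for every algebraic one without non-elementary Fuchsian subgroups. The latter class contains all groups in the theorem that lie in the Weeks lattice [MR, §5.3]. For that class and $\delta\le1$, the mean square estimate has the conjectural exponent $\delta/2$.

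**Remark 2.5.** If $\Lambda$ lies in a circle, then $\delta_\circ=\delta$ and Theorem 2.2 is empty. Otherwise, by compactness, every disc centered on $\Lambda$ contains a disc of comparable size, centered on $\Lambda$, that misses any given circle. Iterating gives $\delta_\circ<\delta$. The leading term is then the one identified in [OS, MO].

**Remark 2.6.** We do not prove the pointwise exponent $\delta/2$, and we do not remove $\delta_\circ$ in general. For groups with cusps we prove only Theorem 2.1.

## 3. Parametrization

**3.1. The group $G$.** We replace $\Gamma$ by its preimage in $G=\mathrm{SL}(2,\mathbb C)$, which doubles all sums. The singular value decomposition gives
$$g=|g|\,g_+g_-+O(|g|^{-1}),$$
with a unit column $g_+$ and a unit row $g_-$. A column $u$ defines a point $[u]\in\mathbb P^1$. A row defines a point through its kernel, and $\ker g_-=[(g^{-1})_+]$. Thus every statement about columns has a counterpart for rows.

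After division by $\sqrt{(2a+1)(2a'+1)}$, the harmonic has the form $A(g_+)B(g_-)$. Here $A$ and $B$ are polynomials on the unit spheres, with
$$\|A\|_{C^k}\ll(a'+1)^k,\qquad \|B\|_{C^k}\ll(a+1)^k.$$
Up to the sign of $c$, both transform by $z^{2c}$ under scalars $|z|=1$, and $|c|\le L$.

For $s=\sigma+i\tau$ put $\chi(z)=|z|^{-2s}(z/|z|)^{2c}$. Extend $A$ and $B$ to nonzero vectors by $A(zu)=\chi(z)A(u)$ and $B(zw)=\chi(z)B(w)$. We study
$$P(s)=\sum_{\gamma\in\Gamma}|\gamma|^{-2s}A(\gamma_+)B(\gamma_-).$$

Write $|f|_t=\sum_{k\le2}t^{-k}|\nabla^kf|$ on the unit sphere. Suppose that $\gamma=uw+O(|\gamma|^{-1})$ and $|\gamma|^2\gg t\gg|s|+|c|$. The mean value theorem gives
$$A(u)B(w)=|\gamma|^{-2s}\Big(A(\gamma_+)B(\gamma_-)+O\big(t|\gamma|^{-2}A^*B^*\big)\Big),\tag{3.1}$$
where $A^*$ and $B^*$ are the maxima of $|A|_t$ and $|B|_t$ within $O(|\gamma|^{-2})$ of $\gamma_+$ and $\gamma_-$.

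**3.2. The limit set.** There are $O(Z^\delta)$ elements with $|\gamma|^2\le Z$, and $[\gamma_+]$ is within $O(|\gamma|^{-2})$ of $\Lambda$. The box dimension of $\Lambda$ is $\delta$ [SU].

Let $\Gamma_Q=\{\gamma\in\Gamma:|\gamma|^2\asymp Q\}$. For convex cocompact groups we use the following standard facts (see [Su]).

1. The Patterson–Sullivan measure $\nu$ is $\delta$-conformal. It gives mass $\asymp r^\delta$ to discs of radius $r\le1$ centered on $\Lambda$.
2. A disc of radius $1/Q$ contains $O(1)$ of the points $[\gamma_+]$, $\gamma\in\Gamma_Q$.
3. Geodesics with endpoints in $\Gamma o\cup\Lambda$ stay within bounded distance of $\Gamma o$. In particular, if $\infty\in g\Lambda$ and $g\Lambda$ meets a fixed disc, then $g\gamma$ is bounded for some $\gamma\in\Gamma$.

Call a product of matrices and vectors *aligned* if consecutive factors satisfy $|gg'|\gg|g||g'|$. If the matrices have large norm, the same inequality then holds for any division of the product into two parts, uniformly in its length.

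A *$\lambda$-net* is a bounded finite family $X$ of points of $\mathbb C$ with two properties. It has $O(1)$ points in each disc of radius $1/\lambda$, and it lies within $O(1/\lambda)$ of a set $g\Lambda$ that contains $\infty$. The net is *strict* if it is a $1/\lambda$-separated subset of $g\Lambda\cap\{|z|\le1\}$.

Magnifying by elements of $\Gamma$ gives the following estimates, for nets and for $\Lambda$ itself.

> **(3.2)** A disc of radius $R/\lambda$, $R\ge1$, contains $O(R^\delta)$ points that are $1/\lambda$-separated. Of these, $O(R^{\delta_\circ+\varepsilon})$ lie within $O(1/\lambda)$ of any given circle or line.

**3.3. Smoothing.** Fix a smooth probability density $\psi$ on $[-1,1]$, and put $\tilde\psi(s)=\int\psi(y)e^{sy}dy$. Let $Z=T^2$ and $U\ge1$.

**Lemma 3.1.** *Let $0<\sigma_1<\delta<\sigma_2$. Suppose that for every harmonic, $P$ is meromorphic on $\sigma_1\le\sigma\le\sigma_2$, with poles in a fixed finite set off the line $\sigma=\sigma_1$, and that $P\ll L^3|s|$ away from this set. Suppose also that, uniformly for $Z'\asymp Z$,*
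$$\int_{(\sigma_1)}P(s)\tilde\psi(s/U)\,Z'^s\,\frac{ds}s\ll L^{7/2}W.\tag{3.3}$$
*Then*
$$\sum_{|\gamma|^2<Z}A(\gamma_+)B(\gamma_-)=\sum\operatorname{Res}\frac{P(s)Z^s}s+O\Big(L^{7/2}\big(W+Z^{\delta+\varepsilon}/U\big)\Big).$$

*Proof.* Replace $Z$ by $Ze^{y/U}$ in the sharp sum and average against $\psi(y)\,dy$. Mellin inversion and a contour shift give the stated formula for this average, since $\tilde\psi(s/U)=1+O(1/U)$ near the poles.

The average differs from the sharp sum by $O(\#\{\gamma:|\log(|\gamma|^2/Z)|\le1/U\})$. This number is at most the difference of the averaged sums for $A=B=1$ at $Ze^{\pm3/U}$, which is $O(W+Z^{\delta+\varepsilon}/U)$. ∎

## 4. Uncertainty principle

In Sections 4 and 5 the group $\Gamma$ is convex cocompact. Write $e(z)=\exp(i\Re z)$. For $\lambda$-nets $X,Y$ let
$$\mathcal F(X,Y)=\big(e(\lambda xy)\big)_{x\in X,\ y\in Y}.$$
Norms refer to counting measure.

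**Theorem 4.1.** $\|\mathcal F(X,Y)\|\ll\lambda^{\kappa+\varepsilon}$.

Let $\kappa_*\le\delta$ be the least exponent for which this holds for strict nets. We write $f\lesssim g$ for $f\le\lambda^{o(1)}g$ as $\lambda\to\infty$. The entrywise product of matrices is denoted by $\circ$, and $\operatorname{col}(M)=\max_y\sum_x|M(x,y)|^2$.

Multiplying the entries of a matrix by $e(f(x)g(y))$, with $f,g$ bounded, changes its norm by a bounded factor; to see this, expand the exponential. So we may move points by $O(1/\lambda)$. We may also translate nets, delete points, or repeat points boundedly often. We call these operations *harmless*. In particular, $\|\mathcal F\|\lesssim\lambda^{\kappa_*}$ for all nets.

**4.1. Blocks.** Let $\lambda=Q^m$, with $m$ fixed and $Q$ a large integer. Put $x_0=0$ and $x_m=x$. For $0<j<m$, let $x_j$ be the lower left corner of the grid square of side $Q^{-j}$ containing $x$. This organizes $X$, and likewise $Y$, into a tree.

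Given $i<j$ and values of $x_i$ and $y_{m-j}$, the points
$$Q^i(x_j-x_i)\qquad\text{and}\qquad Q^{m-j}(y_{m-i}-y_{m-j})$$
form two $Q^{j-i}$-nets. We call their matrix $\mathcal B$ a *block over $[i,j]$*.

**Lemma 4.2.** *Divide $[0,m]$ into intervals $I$. Attach a matrix $M_I$ to each block over $I$, and view these matrices as one function of $(x,y)$. Let $M=\prod_IM_I$. Then*
$$\|\mathcal F\circ M\|\ll\prod_I\max\|\mathcal B\circ M_I\|,\qquad \operatorname{col}(M)\le\prod_I\max\operatorname{col}(M_I).$$
*The bounds persist if $M$ has additional factors $D_j(x_j,y_{m-j})$ of modulus at most $1$, where $j$ runs over endpoints of the intervals.*

*Proof.* We take unit intervals, the general case being the same. Expand
$$\lambda xy=\sum_{i,j}\lambda(x_i-x_{i-1})(y_j-y_{j-1}).$$
The terms with $i+j\ge m+2$ are bounded products $f(x)g(y)$ and may be dropped. Those with $i+j=m+1$ give the blocks. A term with $i+j\le m$ is a function of $(x_i,y_{m-i})$.

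The matrix is therefore a product of $m$ block diagonal matrices, separated by diagonal contractions. The $i$-th of them maps functions of $(x_{i-1},y_{m-i+1})$ to functions of $(x_i,y_{m-i})$. This proves the first bound. For the second, sum over $x_m,x_{m-1},\dots$ in turn. ∎

**4.2. Trapped words.** For a row $w_0$ and letters $\gamma_j\in\Gamma_Q$, put
$$w_j=Q^{-j/2}w_0\gamma_1\cdots\gamma_j.$$

Points of a net produce such words. By §3.2 there are elements $\gamma(x_j)\in\Gamma$ for which the maps
$$g_{x_j}:\ z\longmapsto Q^j\big(g\gamma(x_j)z-x_j\big)$$
are bounded in $G$. Put $\gamma_j=\gamma(x_{j-1})^{-1}\gamma(x_j)\in\Gamma_Q$. If $w_0$ is the bottom row of $g_{x_0}$, then $w_j$ is the bottom row of $g_{x_j}$, and $|w_j|\asymp1$. The product $\gamma_1\cdots\gamma_m$ determines $x$ up to $O(1)$ choices.

The row $w_j$ determines $g_{x_j}\Lambda$ up to translation. Multiplying this row by a scalar $z$ dilates the set by $z^{-2}$.

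Fix $\eta_0>0$. A set $\mathcal E$ of rows of norm $\asymp1$ is *$\lambda$-thin* if, for each complex line through $0$, the points of $\mathcal E$ within $1/\lambda$ of the line can be covered by $O(\lambda^{2-\eta_0})$ balls of radius $1/\lambda$. Thinness passes to $O(1/\lambda)$-neighborhoods.

**Lemma 4.3.** *Given $\eta_0,\varepsilon>0$ and a sufficiently large integer $q$, there are a multiple $n$ of $q$ and a power $m=n^{l_0}$ with the following property. For each $l<l_0$ and each multiple $j<m$ of $qn^l$, let $\mathcal E_{l,j}$ be a $Q^{qn^l}$-thin set. Call a word in $\Gamma_Q^m$ trapped if, for some $w_0$, all $|w_j|\asymp1$ and all the conditions $w_j\in\mathcal E_{l,j}$ hold. Then the trapped words have $O(Q^{m(\kappa_*+\varepsilon)})$ distinct products.*

*Proof.* **Step 1.** Let $H\ge\kappa_*+\varepsilon$, and restrict the $i$-th letter to a set $\mathcal D_i\subset\Gamma_Q$ of size $O(Q^H)$. Fix $w_0$ and a $Q^q$-thin set $\mathcal E$. We claim that for a suitable multiple $n_1$ of $q$, only $O(Q^{n_1H-1})$ aligned products $w_0\gamma_1\cdots\gamma_{n_1}$ have $w_{n_1}\in\mathcal E$.

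Fix the last $q$ letters. They determine the direction of $w_{n_1}$ up to $O(Q^{-q})$. Let $v$ be the adjoint of a unit row in this direction. The condition confines $w_{n_1}v$ to $O(Q^{q(2-\eta_0)})$ discs of radius $Q^{-q}$ in an annulus.

Majorize their union by a sum of Fejér kernels on $\mathbb C^\times$. The majorant is an integral of characters $e(\zeta\log z)$, with $\Im\zeta\in\mathbb Z$ and $|\zeta|\le Q^q$, and its coefficients are $O(Q^{-q\eta_0})$. Put $k_0=\lceil4/\varepsilon\rceil$ and take $q\eta_0\ge4k_0+5$. The frequencies $|\zeta|\le Q^{2k_0+2}$ then contribute an acceptable amount. For each remaining frequency it suffices to save $Q^{-2q-1}$ in the sum of $e(\zeta\log(w_{n_1}v))$ over aligned words.

Choose $k\ge k_0+2$ with $Q^{k+k_0}\le|\zeta|<Q^{k+k_0+1}$. If $n_1$ is large enough, we can cut the word as
$$z_0\,(\mathbf a_1u_1\mathbf a_1')\,z_1\cdots(\mathbf a_Ju_J\mathbf a_J')\,z_J,\qquad J=2q+1.$$
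Here $\mathbf a_i$ and $\mathbf a_i'$ have $k_0$ letters, $u_i$ has $k$ letters, and $z_i$ has at least $3q+1$ letters. Fix all the $z_i$ and $u_i$.

Replacing each $z_i$ by its rank one part changes the character by $O(Q^{-2q-1})$. The sum then factors into $J$ sums of the form
$$\sum_{\mathbf a,\mathbf a'}e\big(\zeta\log(p\,\mathbf a\,u\,\mathbf a'p')\big),\qquad p=(z_{i-1})_-,\quad p'=(z_i)_+.$$
Write $u=|u|u_+u_-+|u|^{-1}u_+'u_-'$. Then
$$p\,\mathbf au\mathbf a'p'=|u|\,(p\mathbf au_+)(u_-\mathbf a'p')\,(1+|u|^{-2}xy),$$
where
$$x=\frac{p\mathbf au_+'}{p\mathbf au_+},\qquad y=\frac{u_-'\mathbf a'p'}{u_-\mathbf a'p'}.$$
Up to unimodular functions of $\mathbf a$ and of $\mathbf a'$, the summand is $e(\zeta|u|^{-2}xy)+O(1/Q)$.

By §3.2, the numbers $x$ and $y$ form nets at the scale $|\zeta||u|^{-2}$, which lies between constant multiples of $Q^{k_0}$ and $Q^{k_0+1}$. Indeed, they are images under rotations of points within $O(Q^{-k})$ of $\Lambda$, and the poles of these rotations are equally close to $\Lambda$. By the definition of $\kappa_*$, each of the $J$ sums is
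$$\ll Q^{(k_0+1)\kappa_*+o(1)}Q^{k_0H}+Q^{2k_0H-1}\ll Q^{2k_0H-1}.$$
This proves the claim.

**Step 2.** Put $n=(4q+2)n_1$. Consider words in $\prod_{i\le n}\mathcal D_i$ that, for some $w_0$, have all $|w_j|\asymp1$ and meet prescribed $Q^q$-thin sets at all multiples $j<n$ of $q$.

Round $w_0$ to one of $O(Q^{4q})$ vectors. This moves each $w_j$ by $O(Q^{-q})$. Applying Step 1 successively $4q+1$ times shows that there are $O(Q^{nH-1})$ such words.

**Step 3.** Put $H_l=3-l/n$, and let $l_0$ be the first index with $H_{l_0}<\kappa_*+\varepsilon$. We claim that for $l\le l_0$, the products of trapped words over each interval $[in^l,(i+1)n^l]$ lie in a set of size $O(Q^{n^lH_l})$. This is trivial for $l=0$. Step 2, with $Q^{n^l}$ in place of $Q$, passes from $l$ to $l+1$. ∎

**4.3. Extremal nets.** We may assume that $\Delta:=2\kappa_*-\delta>0$, since otherwise Theorem 4.1 holds.

Consider pairs $(h,r)$, with $r\ge0$, for which there is a sequence of strict nets with $\lambda\to\infty$ such that:

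* $|Y|\lesssim\lambda^h$;
* $\mathcal F$ has $\gtrsim\lambda^r$ singular values of size $\gtrsim\lambda^{\kappa_*}$.

These pairs form a nonempty closed set, by a diagonal argument. Choose $h$ minimal, and then $r$ maximal. Thus for each $\varepsilon>0$ there is $\eta>0$ such that, for strict nets and large $\lambda$:

> **(4.1)** If $|X|$ or $|Y|$ is at most $\lambda^{h-\varepsilon}$, then $\|\mathcal F\|\le\lambda^{\kappa_*-\eta}$.
>
> **(4.2)** If $|Y|\le\lambda^{h+\eta}$, then at most $\lambda^{r+\varepsilon}$ singular values exceed $\lambda^{\kappa_*-\eta}$.

Put $\beta=2\kappa_*+r-h$. An *$(\eta,\beta')$-splitting* of $\mathcal F$ is a matrix $M$ with
$$\|\mathcal F\circ(1-M)\|\le\lambda^{\kappa_*-\eta},\qquad\operatorname{col}(M)\le\lambda^{\beta'}.$$
Splittings, and the bound (4.1), survive harmless operations and bounded unions, with an arbitrarily small change of parameters.

Suppose that $M$ is a product of $(\eta,\beta')$-splittings of blocks. Telescoping $1-M$ and applying Lemma 4.2 gives
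$$\|\mathcal F\circ(1-M)\|\lesssim\lambda^{\kappa_*}Q^{-\eta}.\tag{4.3}$$

**Lemma 4.4.** *Let $\varepsilon,\eta>0$. If at most $\lambda^{r'}$ singular values of $\mathcal F$ exceed $\lambda^{\kappa_*-\eta}$, then $\mathcal F$ has an $(\eta',2\kappa_*+r'-h+\varepsilon)$-splitting, where $\eta'=\eta'(\eta,\varepsilon)>0$. In particular, if $|Y|\lesssim\lambda^h$, then $\mathcal F$ has an $(\eta'(\varepsilon),\beta+\varepsilon)$-splitting.*

*Proof.* Let $\mathcal F''$ be the part of $\mathcal F$ belonging to the large singular values. Then $\|\mathcal F''\|_{HS}^2\lesssim\lambda^{2\kappa_*+r'}$. So only $\lesssim\lambda^{h-\varepsilon}$ of its columns have squared norm above $\lambda^{2\kappa_*+r'-h+\varepsilon}$.

Put $M=0$ on these columns, where (4.1) applies, and define $M$ by $\mathcal F\circ M=\mathcal F''$ on the others. The last assertion follows from (4.2). ∎

**4.4. Typical dilations.**

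**Lemma 4.5.** *Let $\lambda=Q^q$ with $q\ge12/\Delta$, and suppose that every vertex in the tree of $Y$ has $\lesssim Q^h$ children. There is $\eta_1>0$ such that, for any net $X$, the matrix $\mathcal F_\alpha=\mathcal F(\alpha X,Y)$ has an $(\eta_1,\beta-\Delta/4)$-splitting for all complex $|\alpha|\asymp1$ outside a set of measure $\lambda^{-\Delta/3}$.*

*Proof.* Cover the annulus by $O(Q^2)$ discs of radius $1/Q$. Use the tree of $X$ for every $\alpha X$. As $\alpha$ ranges over one disc, the blocks over unit intervals change harmlessly.

Lemma 4.4 and (4.3) therefore give one matrix $M$ that works on the whole disc:
$$\|\mathcal F_\alpha\circ(1-M)\|\le\tfrac12\lambda^{\kappa_*-\eta},\qquad \|M\|_{HS}^2\lesssim\lambda^{2\kappa_*+r+\varepsilon}.$$
We may assume that $\varepsilon+4\eta<\Delta/6$.

Let $N_\alpha$ count the singular values of $\mathcal F_\alpha$ above $\lambda^{\kappa_*-\eta}$. Testing on the corresponding singular vectors gives
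$$N_\alpha\lambda^{4\kappa_*-4\eta}\ll\|\mathcal F_\alpha^*(\mathcal F_\alpha\circ M)\|_{HS}^2=\sum_{y,y'}\Big|\sum_xM(x,y)\,e\big(\lambda\alpha x(y-y')\big)\Big|^2.$$
By Plancherel and (3.2), the integral of the $(y,y')$ term over the whole annulus is
$$\ll\min(\lambda,|y-y'|^{-1})^\delta\sum_x|M(x,y)|^2.$$
The first factor sums over $y'$ to $O(\lambda^\delta\log\lambda)$. Adding up the discs, we get
$$\int N_\alpha\,d\alpha\lesssim Q^2\lambda^{r-\Delta+\varepsilon+4\eta}=o(\lambda^{r-2\Delta/3}).$$
So $N_\alpha\le\lambda^{r-\Delta/3}$ outside a set of measure $\lambda^{-\Delta/3}$, and Lemma 4.4 applies. ∎

**4.5. Absence of cancellation.**

**Lemma 4.6.** *There is a sequence of strict nets with $|X|,|Y|\lesssim\lambda^{\kappa_*}$ and $\|\mathcal F(X,Y)\|\gtrsim\lambda^{\kappa_*}$.*

*Proof.* Fix $\varepsilon>0$. Take $q,n,m$ from Lemma 4.3, with $\eta_0=\Delta/3$ and $q\ge12/\Delta$. Take a sequence of nets realizing $(h,r)$. After a bounded dilation of $X$ we may assume that $\lambda=Q^m$.

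*Regularizing $Y$.* Sort the points of $Y$ by the dyadic sizes $N_j$ of the sets $\{y':y_j'=y_j\}$. There are $(\log\lambda)^{O(1)}$ classes. By Weyl's inequalities for singular values, one class still realizes $(h,r)$, and we keep only that class.

A vertex at level $j$ now has $O(N_j/N_{j+1})$ children, and the product of these bounds is $\lesssim\lambda^h$. By Lemma 4.2 and (4.1), each bound is $\gtrsim Q^h$. Hence each is $\lesssim Q^h$.

*Exceptional blocks.* Consider the intervals $[j,j+qn^l]$ of Lemma 4.3, and put $\lambda'=Q^{qn^l}$. Call a block over such an interval *exceptional* if it has no $(\eta_1/2,\beta-\Delta/5)$-splitting. Here $\eta_1$ comes from Lemma 4.5, applied at the scale $\lambda'$.

Fix $y$, and let $\mathcal E_{l,j}$ consist of the rows $w_j(x)$ for which the block through $(x,y)$ is exceptional. We claim that this set is $\lambda'$-thin.

Fix one element $w_j(x)$ of it, and let $X_0$ be a maximal $\lambda'$-net of $g_{x_j}\Lambda$ in a large disc. Suppose that another element equals $zw_j(x)+O(1/\lambda')$. The rows of its block arise from $\alpha X_0$ by harmless operations, for every $\alpha$ within $1/\lambda'$ of $z^{-2}$. The columns are fixed by $y$. So all these $\alpha$ lie in the excluded set of Lemma 4.5. Thus $z$ lies in $O(\lambda'^{\,2-\Delta/3})$ discs of radius $1/\lambda'$, as claimed.

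Let $D(x,y)=1$ if all the blocks through $(x,y)$ over these intervals are exceptional, and $D(x,y)=0$ otherwise. By Lemma 4.3, each column of $D$ has $O(\lambda^{\kappa_*+\varepsilon})$ nonzero entries.

*Decomposition.* List the intervals in order of decreasing length. Write $1-D$ as a sum, according to the first interval $I$ whose block is not exceptional.

For such a term, divide $[0,m]$ into intervals of length $|I|$. The conditions on $I$ and on earlier intervals are factors of the kind allowed in Lemma 4.2. Over $I$, use the $(\eta_1/2,\beta-\Delta/5)$-splitting. Over the other intervals, use $(\eta,\beta+\varepsilon')$-splittings, with $\varepsilon'<\min(\varepsilon,\Delta/(10m))$. For $D$ itself, use a product $M$ of $(\eta,\beta+\varepsilon')$-splittings over unit intervals.

By (4.3) and Lemma 4.2, we obtain
$$\mathcal F=S+E_1+E_2,\qquad S=\mathcal F\circ D\circ M,$$
where, for some $\eta>0$,
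$$\|E_1\|\le\lambda^{\kappa_*-\eta},\qquad\|E_2\|_{HS}^2\le\lambda^{2\kappa_*+r-\eta},\qquad\|S\|_{HS}^2\lesssim\lambda^{2\kappa_*+r+\varepsilon}.$$

Let $\Pi$ project onto $\lambda^{r-o(1)}$ left singular vectors of $\mathcal F$ with singular values $\gtrsim\lambda^{\kappa_*}$. Then $\|\Pi S\|_{HS}^2\gtrsim\lambda^{2\kappa_*+r}$. So some nonzero column $v$ of $S$ satisfies $\|\Pi v\|\gtrsim\lambda^{-\varepsilon}\|v\|$. Its support $X'$ satisfies
$$|X'|\ll\lambda^{\kappa_*+\varepsilon},\qquad\|\mathcal F(X',Y)\|\gtrsim\lambda^{\kappa_*-\varepsilon}.$$
Let $\varepsilon\to0$ along a diagonal sequence. By (4.1) we get $h\le\kappa_*$, and the lemma follows. ∎

**4.6. Proof of Theorem 4.1.** We use the following consequence of [Sh, Theorem 1.2]. Norms of measures are $\ell^2$ norms of their masses.

> Given $\varepsilon>0$ and a sufficiently large integer $\ell$, there is $\eta>0$ such that the following holds for large $\lambda=2^{\ell S}$. Let $\mu_1,\mu_2$ be probability measures on $\lambda^{-1}\mathbb Z^2\cap[0,1)^2$ with $\|\mu_1*\mu_2\|_2\ge\lambda^{-\eta}\|\mu_1\|_2$. Then there are integers $k_0,\dots,k_{S-1}\in\{0,1,2\}$, with mean $\bar k$, and a set $X_2\subset\operatorname{supp}\mu_2$ with $\mu_2(X_2)\ge\lambda^{-\varepsilon}$, such that:
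>
> * $\|\mu_1\|_2^2\ll\lambda^{3\varepsilon-\bar k}$;
> * in each dyadic square of side $2^{-\ell j}$, the set $X_2$ lies within $O(2^{-\ell(j+1)})$ of an affine subspace of dimension $k_j$.

The first conclusion follows from (A1)–(A4) there. The set $X_2$ comes from (B1) and (B4).

Take $X,Y$ from Lemma 4.6, so that $\|\mathcal F\|^2\gtrsim|X||Y|\gtrsim\lambda^{2\kappa_*}$. Fix an integer $k>1+1/\eta$. Translate the nets, shrink them by a constant factor and round them to a grid, so that their $k$-fold sums fit the statement above. Let $\mu_X,\mu_Y$ be the resulting probability measures, and let $\check\mu$ denote the reflection of $\mu$.

Since $\operatorname{tr}(\mathcal F^*\mathcal F)^2\ge\|\mathcal F\|^4$, the mean of $e(\lambda'xy)$ against $(\mu_X*\check\mu_X)\otimes(\mu_Y*\check\mu_Y)$ is $\gtrsim1$, for some $\lambda'\asymp\lambda$. The Fourier transforms of these two measures are nonnegative. Applying Jensen's inequality twice gives the same lower bound for their $k$-th convolution powers. The large sieve now gives
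$$\lambda\,\|\mu_X^{*k}\|_2\,\|\mu_Y^{*k}\|_2\gtrsim1.\tag{4.4}$$

All the norms $\|\mu_X^{*i}\|_2$ lie in $[\lambda^{-1},1]$. Hence for some $i<k$ the inverse theorem applies to $\mu_1=\mu_X^{*i}$ and $\mu_2=\mu_X$.

By (3.2), a square at level $j$ has $O_\varepsilon(2^{\ell(\kappa k_j+\varepsilon)})$ children that meet $X_2$. This uses $\delta_\circ\le\kappa$ when $k_j=1$, and $\delta\le2\kappa$ when $k_j=2$. For large $\ell$ we conclude that
$$|X|\ll\lambda^{\kappa\bar k+O(\varepsilon)}\ll\lambda^{O(\varepsilon)}\|\mu_X^{*k}\|_2^{-2\kappa}.$$
The same holds for $Y$. By (4.4), $|X||Y|\lesssim\lambda^{2\kappa+O(\varepsilon)}$. Hence $\kappa_*\le\kappa$. ∎

## 5. Decay of transfer operators

Assume that $\kappa<\delta$. Fix $\varepsilon>0$, then a large constant $Q$, and then a large $t_0=t_0(Q)$. The constants denoted by $C$ do not depend on $Q$.

**5.1. The operators.** For $\gamma\in\Gamma_Q$, let $\omega_\gamma:\mathbb P^1\to[0,1]$ be supported where $|\gamma u|\gg|\gamma||u|$, with $C^4$ norm at most $C$. On $\chi$-homogeneous functions put
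$$\mathcal Lf(u)=\sum_{\gamma\in\Gamma_Q}\omega_\gamma(u)f(\gamma u).$$
We use two choices of weights.

* **(I)** $\sum_\gamma\omega_\gamma(\gamma^{-1}u)=1$ near $\Lambda$. This is possible because the images under $\gamma$ of the allowed supports are discs of radius $\asymp1/Q$, covering a neighborhood of $\Lambda$ with bounded multiplicity.
* **(II)** $\omega_\gamma(u)=1$ whenever $|\gamma u|^2/|u|^2\asymp|\gamma|^2\asymp Q$, with prescribed large constants.

Let $I$ run over the discs of radius $2/t$ centered at a maximal $1/t$-separated subset of $\Lambda$. Put
$$\|f\|_t^2=\sum_I\sup_I|f|_t^2.$$

**Lemma 5.1.** *If $0\le\sigma\le3$ and $|\tau|+|c|\asymp t\ge t_0$, then $\|\mathcal Lf\|_t\le Q^{\kappa+\varepsilon-\sigma}\|f\|_t$.*

*Proof.* Group the discs $I$ into boundedly overlapping discs $D$, centered on $\Lambda$, whose radius is a small multiple of $Q/t$. If $\omega_\gamma$ does not vanish on $D$, then $\gamma(2D)$ lies within $1/t$ of $\Lambda$. These images have bounded overlap as $D$ and $\gamma$ vary.

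Parametrize $D$ by $u=u_0+xu_1$, where $[u_0]$ is its center and $[u_1]\in\Lambda$ is far from it. Put
$$y_\gamma=\frac{\gamma_-u_1}{\gamma_-u_0},\qquad \tilde u=\frac{\gamma u}{|\gamma|\,\gamma_-u}.$$
Then
$$f(\gamma u)=\chi(|\gamma|\gamma_-u_0)\,\chi(1+xy_\gamma)\,f(\tilde u).$$
The first factor is $O(Q^{-\sigma})$ and does not depend on $x$. The second is $e(\zeta xy_\gamma)+O(Q^2/t)$, with $\zeta=-2\tau-2ic$. The $y_\gamma$ form a $Q$-net. If we choose one point in each $I\subset D$, the numbers $x'=tx/Q$ form another.

As a function of $x'$, the amplitude $\omega_\gamma(u)f(\tilde u)$ has $C^2$ norm $O(\sup_{\gamma(2D)}|f|_t)$. Cut it off smoothly and expand it in a Fourier series. Since $x'$ has two real dimensions, the coefficients $f_{\gamma,n}$ satisfy
$$\sum_n\Big(\sum_\gamma|f_{\gamma,n}|^2\Big)^{1/2}\ll\Big(\sum_\gamma\sup_{\gamma(2D)}|f|_t^2\Big)^{1/2}.$$
Apply Theorem 4.1 to each mode and sum over $D$. This bounds the undifferentiated part of $\|\mathcal Lf\|_t$ by $CQ^{\kappa+\varepsilon/2-\sigma}\|f\|_t$.

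Now consider a normalized derivative $t^{-1}\nabla$. If it falls on the character, it produces a bounded coefficient depending only on $\gamma$, up to a negligible error, and the same argument applies. If it falls on the amplitude, it gains a factor $1/Q$. The trivial estimate then gives $CQ^{\delta-1-\sigma}\|f\|_t$, which suffices because $\delta-1<\delta/2\le\kappa$. ∎

**5.2. Continuation of $P$.** Use the weights (I). Let $P_t(A,B)$ be the part of $P$ with $|\gamma|^2>C_Qt$, where $C_Q$ is large. Let $\mathcal L'$ be the counterpart of $\mathcal L$ acting on functions of rows.

**Lemma 5.2.** *Let $t\gg|s|+|c|$ and $t\ge t_0$. The difference $\mathcal H(A,B)=P_t(A,B)-P_t(\mathcal LA,B)$ continues holomorphically to $\sigma>\delta-1$. For $\delta/2\le\sigma\le3$ it satisfies*
$$\mathcal H(A,B)\ll_Q t^{-\sigma}\|A\|_t\|B\|_t.$$
*The same holds with $\mathcal L'$ acting on $B$.*

*Proof.* Insert the partition of unity in $P_t(A,B)$. Match the term $\gamma\gamma'$, $\gamma\in\Gamma_Q$, with the term $(\gamma,\gamma')$ of $P_t(\mathcal LA,B)$.

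By (3.1), their difference is $O_Q(t|\gamma'|^{-2-2\sigma}A^*B^*)$. The unmatched terms have $|\gamma'|^2\asymp_Qt$ and satisfy the same bound.

Among the elements with $|\gamma'|^2\asymp W\gg t$, only $O((W/t)^\delta)$ have $[\gamma'_+]$ in a given disc $I$, and likewise for $\gamma'_-$. By Cauchy–Schwarz, this range contributes
$$\ll_Q(W/t)^{\delta-1}W^{-\sigma}\|A\|_t\|B\|_t.$$
Sum over dyadic $W$. ∎

Suppose that $|\tau|+|c|\asymp t\ge t_0$ and $\sigma\ge\kappa+2\varepsilon$. Telescoping and Lemma 5.1 give
$$P=P_0+\sum_{j\ge0}H_j,\qquad H_j\ll t^{-\sigma}\|\mathcal L^jA\|_t\,\|\mathcal L'^jB\|_t.\tag{5.1}$$
Here $P_0$ is the sum over $|\gamma|^2\le C_Qt$. Each $H_j$ is holomorphic, and obeys the stated bound, for $\delta/2\le\sigma\le3$.

**Proposition 5.3.** *The series $P$ continues meromorphically to $\sigma\ge\kappa+2\varepsilon$, with poles in a finite set independent of the harmonic. Away from this set, for $\sigma\le3$,*
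$$P(s)\ll L^2(|s|+|c|)^{\max(\delta-\sigma,\ \varepsilon)}.$$

*Proof.* We have $\|A\|_t\|B\|_t\ll L^2t^\delta$. So for large $|\tau|+|c|$ the assertion follows from (5.1).

For bounded $\tau$ and $c$, take $t$ bounded and write $P_t(A,B)=\mathcal H((1-\mathcal L)^{-1}A,B)$. On the whole sphere,
$$\|\mathcal Lf\|_{C^2}\le C^{1+\sigma}Q^{\delta-\sigma-2}\|f\|_{C^2}+O_{Q,s,c}(\|f\|_{C^1}).$$
So the essential spectral radius of $\mathcal L$ on $C^2$ is less than $1$ [He]. Also $1-\mathcal L$ is invertible for large $\sigma$. The analytic Fredholm theorem shows that $(1-\mathcal L)^{-1}$ is meromorphic. ∎

**5.3. Mean squares.** Define
$$\mathcal N(R,t)=\sum_{|\gamma|\le R}\nu\Big\{[u]:\ \Big|\log\frac{|\gamma u|}{|u|}\Big|\le\frac1t\Big\}.$$
For $|\gamma|>1$, the set in braces is an annulus of radius $O(1/|\gamma|)$ and width $\asymp1/(t|\gamma|)$. Hence $\mathcal N(R,1)\ll R^\delta$.

Let $2\le M\le t$. Cover the part of $\Lambda$ in this annulus by discs contained in the annulus for $t/M$, and apply (3.2) in each disc. This gives
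$$\mathcal N(R,t)\ll1+M^{\kappa-\delta+\varepsilon}\,\mathcal N(R,t/M).\tag{5.2}$$

**Lemma 5.4.** *Let $R=Q^j$. For the weights (II), with $\sigma=c=0$,*
$$R^\delta\mathcal N(R,t)\ll\frac1t\int_{-t}^t\int|\mathcal L^j1|^2\,d\nu\,d\tau.\tag{5.3}$$
*For either choice of weights, if $|c|\le t$ and $\|A\|_{C^k}\ll t^k$ for $k\le4$, then*
$$\frac1t\int_{-2t}^{2t}\|\mathcal L^jA\|_t^2\,d\tau\ll C^jt^\delta R^{\delta-2\sigma}\,\mathcal N(C^jR,t/C).\tag{5.4}$$

*Proof.* Write $\mathcal L^jf(u)=\sum_{\mathbf a}\omega_{\mathbf a}(u)f(\mathbf au)$, summed over words with $j$ letters. The products $\mathbf au$ are aligned. So $\log|\mathbf au|$ has bounded derivatives near the support of $\omega_{\mathbf a}$ on the unit sphere.

Let $\gamma$ and $\xi\in\Lambda$ contribute to $\mathcal N(R,t)$. The rays from $o$ and from $\gamma^{-1}o$ to $\xi$ are a bounded distance apart at time $\log R$. Choose an orbit point $\mathbf ao$ there. Following the two rays, we can write both $\mathbf a$ and $\mathbf a'=\gamma\mathbf a$ as words of weight $1$ at $[u]=\mathbf a^{-1}\xi$. They satisfy
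$$\big|\log|\mathbf au|-\log|\mathbf a'u|\big|\le1/t.\tag{5.5}$$
Also $d\nu([u])\asymp R^\delta d\nu(\xi)$. Bounding the number of pairs (5.5) by a Fejér kernel gives (5.3).

For (5.4), use Sobolev's inequality to bound each supremum by $L^2$ averages of normalized derivatives of order at most $4$. Each derivative is a polynomial in $\tau/t$. Its coefficients are sums of the exponentials $|\mathbf au|^{-2i\tau}$, with weights $O(C^jR^{-\sigma})$.

The mean value theorem for Dirichlet polynomials bounds their mean squares in terms of the number of pairs (5.5). Moving $u$ to points of $\Lambda$ in the same disc replaces $1/t$ by $C/t$. Each disc has $\nu$-measure $\asymp t^{-\delta}$.

Finally substitute $\gamma=\mathbf a'\mathbf a^{-1}$ and $\xi=[\mathbf au]$. This substitution has multiplicity at most $C^j$ and Jacobian at most $C^jR^\delta$, and $|\gamma|\le C^jR$. ∎

Put
$$b=2\kappa-\delta,\qquad p=\max\Big\{\delta,\ \frac b{\delta-\kappa}\Big\},$$
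so that $0\le b/p\le\delta-\kappa<1$.

**Proposition 5.5.** $\mathcal N(t^{1/p},t)\ll t^\varepsilon$ *for every $\varepsilon>0$.*

*Proof.* Let $\varrho=\limsup\log\mathcal N(t^{1/p},t)/\log t$, so that $\varrho\le1$. Put $R=t^{1/p}$, and let $t_1\le t$. Since $Q$ is large, factors $C^j$ are $O(t^\varepsilon)$. We suppress all factors $t^{O(\varepsilon)}$.

Apply (5.3) to $\mathcal N(R,t_1)$, rounding $R$ up to a power $Q^j$. The range $|\tau|\le t_0$ contributes $R^\delta/t_1$ to the bound for $\mathcal N(R,t_1)$.

In a dyadic range $|\tau|\asymp t'$, let $j'$ be maximal with $(CQ)^{j'}\le(t'/C)^{1/p}$. Apply (5.4) to the first $j'$ operators and Lemma 5.1 to the rest. Since $\int|f|^2d\nu\ll t'^{-\delta}\|f\|_{t'}^2$, this range contributes
$$\frac{t'}{t_1}\Big(\frac R{t'^{1/p}}\Big)^bt'^\varrho.$$
This expression increases with $t'$. Taking $t_1=t/M$, we get
$$\mathcal N(R,t/M)\ll M+M^{b/p}(t/M)^\varrho.$$
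Now (5.2) gives $\mathcal N(R,t)\ll M+(t/M)^\varrho$.

If $\varrho>0$, choose $M=t^{\varrho/2}$ and let $\varepsilon\to0$. We obtain $\varrho\le\max\{\varrho/2,\ \varrho-\varrho^2/2\}$, a contradiction. ∎

## 6. Proof of Theorem 2.1

In this section $\Gamma$ may have cusps, and $\delta>1$. Let $1<\sigma<2$ and $t\ge|s|+L$.

**6.1. Setup.** Multiply $A$ and $B$ by smooth cutoffs at scale $1/t$ that equal $1$ within $C/t$ of $\Lambda$. Their supports have measure $O(t^{\delta-2+\varepsilon})$. This alters only the terms of $P$ with $|\gamma|^2\le t$, and these total $O(t^{\delta-1})$.

Fix a nonzero bi-$\mathrm{SU}(2)$-invariant function $\phi\ge0$ in $C_c^\infty(G)$. Put
$$v(g)=A(ge_1)\phi(g),\qquad v'(g)=B(e_1^{\mathsf T}g^{-1})\phi(g).$$
Let $V,V'$ be their periodizations on $\Gamma\backslash G$. For any $\mathbf x$ in the Lie algebra,
$$\|V\|_2,\ \ \|V'\|_2,\ \ t^{-1}\|\mathbf xV\|_2,\ \ t^{-1}\|\mathbf xV'\|_2\ \ll\ t^{(\delta-2+\varepsilon)/2}.\tag{6.1}$$

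Let $\pi$ be the right regular representation and $a_r=\operatorname{diag}(e^{r/2},e^{-r/2})$. Write $(\cdot,\cdot)$ for the bilinear pairing on $L^2(\Gamma\backslash G)$. Put
$$\varphi_W(r)=(\pi(a_r)V',W),\qquad \mathcal I(W)=\int_{\log t}^\infty e^{(2-s)r}\varphi_W(r)\,dr.$$
For smooth vectors $W$, the decay of matrix coefficients gives $\varphi_W(r)\ll e^{(\delta-2+\varepsilon)r}$, and likewise for its derivatives [KO, §5]. So the integral converges for $\sigma>\delta$.

Unfolding $\mathcal I(V)$ gives a sum over $\gamma$ of integrals over $r$ and $g$, in which $\gamma=ga_rg'^{-1}$ with $g,g'\in\operatorname{supp}\phi$. Then
$$\gamma=e^{r/2}(ge_1)(e_1^{\mathsf T}g'^{-1})+O(e^{-r/2}),$$
so (3.1) applies. The remaining integral is
$$\int_{\log t}^\infty\int_Ge^{2r}\phi(g)\phi(\gamma^{-1}ga_r)\,dg\,dr.$$
It is bounded, and it vanishes unless $|\gamma|^2\gg t$. By the formula for Haar measure in polar coordinates, it equals $J_0+O(|\gamma|^{-4})$ for $|\gamma|^2\ge Ct$, with a constant $J_0>0$. Hence
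$$P(s)=J_0^{-1}\mathcal I(V)+O(t^{\delta-1}),\tag{6.2}$$
with an error term that is holomorphic for $\sigma>1$.

**6.2. Spectral decomposition.** Let $\mathbf h,\mathbf e,\mathbf f$ be the standard holomorphic generators of the complexified Lie algebra, or the antiholomorphic ones. Put
$$\Omega=(\mathbf h+1)^2+4\mathbf f\mathbf e.$$
On $\pi(a_r)V'$, the two choices of $\mathbf h$ act as $\partial_r\mp c$. We take the one that gives $\partial_r+|c|$. Since $\mathbf e\,\pi(a_r)=e^{-r}\pi(a_r)\mathbf e$, we have
$$\varphi_{\Omega W}=(\partial_r+1+|c|)^2\varphi_W-4e^{-r}\big(\pi(a_r)\mathbf eV',\mathbf fW\big).\tag{6.3}$$

The operator $\Omega$ acts on the principal series by scalars $\mu^2$ with $\Re\mu\in\mathbb Z$. The only other constituents of $L^2(\Gamma\backslash G)$ are the finitely many complementary series [LP], on which it acts by $(s_n-1)^2$.

Put $z=s-1+|c|$. It follows that $(\Omega-z^2)^{-1}$ is meromorphic for $1<\sigma<2$. It has at most simple poles at the points $s_n$, and no poles if $c\ne0$. Away from the poles and the edges of the strip, its norm is $O(1/|z|)$.

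Take $W=(\Omega-z^2)^{-1}V$. The resolvent commutes with $G$, so $W$ is smooth. For $\delta<\sigma<2$, integrate (6.3) against $e^{(2-s)r}$ and integrate by parts twice. This expresses $\mathcal I(V)=\mathcal I(\Omega W)-z^2\mathcal I(W)$ as the sum of boundary terms at $r=\log t$ and
$$-4\int_{\log t}^\infty e^{(1-s)r}\big(\pi(a_r)\mathbf eV',\mathbf fW\big)\,dr.$$
By unitarity, this integral converges for all $\sigma>1$. By (6.1), it and the boundary terms are $O(t^{\delta+1-\sigma+\varepsilon}/|z|)$.

**6.3. Error term.** Since $t$ is arbitrary, (6.2) continues $P$ to $\sigma>1$, with the poles just described. Choosing $t=|s|+L$ gives, away from these poles,
$$P(s)\ll L^2|s|^{\delta-1+\varepsilon}\qquad(1+\varepsilon\le\sigma\le2-\varepsilon).$$
So (3.3) holds on $\sigma_1=1+\varepsilon$ with $W=Z^{1+\varepsilon}U^{\delta-1+\varepsilon}$. Take $U=Z^{1-1/\delta}$ in Lemma 3.1, and restore the normalizing factor $O(L^{1/2})$. ∎

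## 7. Proof of Theorem 2.2

We may assume that $\kappa<\delta$. Choose a line $\sigma_1\in[\kappa+2\varepsilon,\kappa+3\varepsilon]$ that avoids the finite set in Proposition 5.3. Let $\mathcal R$ consist of the poles to its right. Put $U=Z^{\delta/(\delta+2)}$. We estimate the integral (3.3), suppressing factors $Z^{O(\varepsilon)}$.

**7.1. Low and high frequencies.** By Proposition 5.3, the range $|\tau|\le Lt_0$ contributes $O(L^{7/2}Z^\kappa)$. The range $|\tau|>UZ^\varepsilon$ contributes $O(L^3)$, because $\tilde\psi$ decays rapidly.

**7.2. Intermediate frequencies.** Consider a dyadic range $t\le|\tau|\le2t$, with $Lt_0\le t\le UZ^\varepsilon$. Let $J$ be maximal with $(CQ)^J\le(t/C)^{1/p}$. By (5.4) and Proposition 5.5,
$$\frac1t\int_{-2t}^{2t}\|\mathcal L^jA\|_t^2\,d\tau\ll t^\delta Q^{j(\delta-2\sigma)}\qquad(j\le J),\tag{7.1}$$
and the same holds for $B$. Split (5.1) as $P=P_1+P_2$, where
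$$P_1=P_0+\sum_{j<J}H_j,\qquad P_2=\sum_{j\ge J}H_j.$$

We leave $P_2$ on the line $\sigma_1$. By Lemma 5.1, it is bounded by a multiple of $t^{-\sigma_1}\|\mathcal L^JA\|_t\|\mathcal L'^JB\|_t$. By (7.1) and Cauchy–Schwarz, it contributes $O(Z^\kappa t^{\delta-\kappa-b/p})$.

For $P_1$ we move the segment to the line $\sigma=\delta/2$. There (7.1) gives a contribution $O((Zt)^{\delta/2})$.

On the two horizontal sides, Lemma 5.1 gives $P_1\ll t^{\delta-\sigma}Q^{2J(\kappa-\sigma)}$. We have $tQ^{2J}\le t^{1+2/\delta}\ll Z$ and $\delta-\kappa<1$. So these sides contribute $O(Z^\kappa)$.

**7.3. Conclusion.** Thus (3.3) holds with
$$W=Z^\kappa+(ZU)^{\delta/2}+Z^\kappa U^{\delta-\kappa-b/p}.$$
Both $(ZU)^{\delta/2}$ and $Z^\delta/U$ equal $Z^{\delta(\delta+1)/(\delta+2)}$. The last term of $W$ has this same value when $p=\delta$, and it equals $Z^\kappa$ otherwise. Since $\frac{\delta(\delta+1)}{\delta+2}>\frac\delta2$, Lemma 3.1 gives the pointwise estimate.

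For the mean square, note that the Mellin transform of $E(\sqrt Z)$ over $Z\ge1$ is a constant multiple of $P(s)/s$, minus its principal parts at $\mathcal R$. By Proposition 5.3, it lies in the Hardy space $H^2$ of every half-plane $\Re s>\sigma$ with $\sigma>\max(\sigma_1,\delta-\frac12)$. The Paley–Wiener theorem gives
$$\int_1^\infty|E(\sqrt Z)|^2Z^{-2\sigma-1}\,dZ<\infty,$$
which implies the stated bound. ∎

## 8. Proof of Proposition 2.3

The critical exponent of a subgroup of $\Gamma$ is at most the dimension of its limit set [BJ], so $\delta_F\le\delta_\circ$. Suppose that $d:=\delta_\circ>\delta/2$. We show that $\delta_F\ge d$. By Theorem 4.1, $\kappa_*\le d$.

**8.1. Rich directions are thin.** Put $\eta_0=(2d-\delta)/4$. Suppose that a $\lambda$-net meets $J$ strips of width $O(1/\lambda)$, in $1/\lambda$-separated directions, in at least $\lambda^{d-\eta_0}$ points each.

Two strips at angle $\phi$ share $O(1/\phi)$ points. Córdoba's Cauchy–Schwarz argument gives
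$$(J\lambda^{d-\eta_0})^2\ll\lambda^\delta\cdot J\lambda\log\lambda,$$
so $J\ll\lambda^{1-\eta_0}$.

Now consider the bounded $g\in G$ for which a $\lambda$-net of $g\Lambda\ni\infty$ has $\lambda^{d-\eta_0}$ points in a horizontal strip of width $O(1/\lambda)$. It follows that the bottom rows of these $g$ form a $\lambda$-thin set.

**8.2. Rich circles recur.** Fix a small $\varepsilon>0$, and take $m$ from Lemma 4.3. Put $\lambda=Q^m$ and $\mu=\lambda^{\sqrt\varepsilon}$.

Take a circle that nearly attains $\delta_\circ$ at a scale $r$. Magnify its richest arc of length $r^{2/3}$, which is straight to within $r$. By (3.2) we obtain, along a sequence, $\mu\lambda$-nets of $g\Lambda$ with $g$ bounded, lying within $O(1/\mu\lambda)$ of $\mathbb R$ and having $\gtrsim(\mu\lambda)^d$ points.

Again by (3.2), there are $\gtrsim\mu^d$ disjoint intervals of length $1/\mu$ that each carry $\gtrsim\lambda^d$ of these points. Magnify them by elements $\gamma_i^{-1}$, with $\gamma_i\in\Gamma_\mu$. We obtain $\lambda$-nets $X_i$ along the circles $C_i=\gamma_i^{-1}C$, where $C=g^{-1}\mathbb R$.

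Most points of $X_i$ have the following property: in every interval of Lemma 4.3, of scale $\lambda'$ say, their ancestor has at least $\lambda'^{\,d-\eta_0}$ descendants. Indeed, by (3.2), the points for which this fails in a given interval number $\lesssim\lambda^d\lambda'^{-\eta_0}$.

By §8.1, the words of the other points are trapped, with thin sets that do not depend on $i$. Their products form sets $\mathcal D_i$ of size $\gtrsim\lambda^d$, with $[\gamma_+]$ within $O(1/\lambda)$ of $C_i$ for $\gamma\in\mathcal D_i$. By Lemma 4.3, $|\bigcup_i\mathcal D_i|\ll\lambda^{d+\varepsilon}$.

By Cauchy–Schwarz, one of these sets shares $\gtrsim\lambda^{d-\varepsilon}$ elements with each of $\gtrsim\mu^{d-\sqrt\varepsilon}$ others. By (3.2), each such intersection gives three points at mutual distances at least $\lambda^{-2\varepsilon/d}$. The corresponding circles therefore agree to within $\lambda^{-1/2}$.

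Let $H$ be a Hermitian form of determinant $-1$ defining $C$. After fixing a sign, we obtain a set $\mathcal S\subset\Gamma_\mu$, with $|\mathcal S|\gtrsim\mu^{d-\sqrt\varepsilon}$, such that
$$\gamma^*H\gamma-\gamma'^*H\gamma'\ll\lambda^{-1/2}\qquad(\gamma,\gamma'\in\mathcal S).$$

**8.3. A Fuchsian subgroup.** The equations $\gamma^*H'\gamma=\gamma'^*H'\gamma'$ are linear in the four real entries of $H'$. Their coefficients lie in a fixed number field and have height $\mu^{O(1)}$. By Liouville's inequality, their nonzero minors are at least $\mu^{-O(1)}$.

Cramer's rule gives an exact solution $H'$ within $\mu^{O(1)}\lambda^{-1/2}$ of $H$. For small $\varepsilon$ it is indefinite. So all the elements $\gamma\gamma'^{-1}$, with $\gamma,\gamma'\in\mathcal S$, preserve one circle.

Put $\rho=\mu^{2\sqrt\varepsilon/d}$. By (3.2), only $\lesssim(\mu/\rho)^d=o(|\mathcal S|)$ elements of $\mathcal S$ have $[\gamma_+]$ in a given disc of radius $1/\rho$. The same bound holds for $\gamma_-$. Indeed, that condition fixes a right factor of $\gamma$ in $\Gamma_\rho$, up to $O(1)$ choices, and the left factor points along $C$.

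Hence at least $(|\mathcal S|/2)^{2k}$ products $\gamma_1\gamma_2^{-1}\cdots\gamma_{2k-1}\gamma_{2k}^{-1}$ have cancellation of length $O(\log\rho)$ at each junction. Each group element arises from at most $\rho^{O(k)}$ of them, and has squared norm at most $(O(\mu))^{2k}$.

Letting $k\to\infty$, we see that the stabilizer of the circle has critical exponent at least $d-O(\sqrt\varepsilon)$. Since $\varepsilon$ is arbitrary, $\delta_F\ge d$. ∎
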